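# A smooth counterexample to Shub's growth rate conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1974 Shub asked whether the number of fixed points of the iterates of a smooth self-map of a closed manifold must grow at least at the exponential rate of their Lefschetz numbers. We show that it need not, even for $C^\infty$ maps of spheres. On every sphere of dimension at least $17$ we construct a $C^\infty$ map of degree two with exactly one periodic orbit of each least period $n\ge 2$. The construction sends every periodic orbit of a horseshoe through a period-doubling cascade and merges the orbits that the cascades leave behind.

## 1. Introduction

Let $f$ be a smooth self-map of a closed manifold, and let $L(f^n)$ be the Lefschetz number of $f^n$. Shub [S1, Problem 4] asked whether

$$\limsup_{n\to\infty}\frac1n\log\#\operatorname{Fix}(f^n)\ \ge\ \limsup_{n\to\infty}\frac1n\log|L(f^n)|. \tag{1}$$

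This is known as Shub's growth rate conjecture, or the Shub–Sullivan conjecture. Shub returned to it in his 2006 ICM address [S2]. For a map of a sphere of degree $\pm d$, $d\ge2$, the right side is $\log d$.

**Previous results.** Shub and Sullivan [SS] observed that (1) fails for continuous maps. They proved that a $C^1$ map with unbounded Lefschetz numbers has infinitely many periodic points.

Inequality (1) has since been proved under additional hypotheses. Pugh and Shub [PS] treated latitude-preserving maps of $S^2$. Hernández-Corbato and Ruiz del Portal [HR] treated maps of $S^2$ whose periodic orbits are isolated invariant sets. Hernández-Corbato, Moreno-Becerra and Sánchez-Gabites [HMS] recently treated surface maps that preserve a singular foliation. Exponential lower bounds for special maps of higher-dimensional spheres are given in [GMN, BH]. See [X] for a survey.

The best result in the negative direction is due to Graff and Jezierski [GJ]. On a closed simply connected manifold of dimension at least three, and for each fixed $r$, every homotopy class contains a $C^1$ map with very few periodic points up to period $r$. The map depends on $r$, so this does not decide (1).

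The recent $C^1$ counterexample [O] to Shub's *entropy* conjecture concerns a different inequality, which is true for $C^\infty$ maps by Yomdin's theorem [Y].

We disprove (1) in class $C^\infty$, and hence in every class $C^r$.

**Theorem.** *Let $N\ge17$ and $d\ge2$. For each choice of sign there is a $C^\infty$ map $f:S^N\to S^N$ of degree $\pm d$ that has exactly two fixed points and exactly one periodic orbit of least period $n$ for every $n\ge2$. Thus*

$$\#\operatorname{Fix}(f^n)=1+\sum_{k\mid n}k\ \le\ 1+n(1+\log n),\qquad\text{while}\qquad |L(f^n)|\ge d^n-1 .$$

For prime periods this is within one point of the optimum. If a $C^1$ map of degree $\pm d$ has finitely many points of each period, then the indices of its iterates at its fixed points are bounded [SS]. The Lefschetz formula then forces $\#\operatorname{Fix}(f^p)\ge p+1$ for all large primes $p$. Our map has $p+2$ such points.

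The theorem does not decide the special case of $S^2$, or the versions of (1) for diffeomorphisms or real-analytic maps.

**The idea.** Sander and Yorke [SY], building on [MY, YA], follow a periodic orbit through a family of maps and discard the flip orbit left behind at each period doubling. The arc of orbits so obtained carries an index. It can end inside a compact region only if its periods tend to infinity, that is, in a cascade. They use this to find cascades. We use cascades to dispose of periodic orbits.

In §§3–4 we continue an entire horseshoe along a parameter $s\in[0,1)$, so that each of its periodic orbits doubles infinitely often. Its limit at $s=1$ has no periodic points. The flip orbits left behind are continued separately, and all those of period $n$ converge to a single orbit. In §5 we make $s$ a dynamical variable. Its drift destroys every periodic orbit except these limits. In §6 we pass to the sphere.

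Our families are far from generic, so we use the idea of [SY] but none of its theorems. Three other ideas are borrowed. Infinite period doubling was used to remove sinks by Bowen and Franks [BF]. Continuation of isolated invariant sets and slow parameter drift come from Conley index theory [C, R]. The operation (2) below is a standard operation on prefix codes, related to Lazard elimination [BPR].

Throughout, smooth means $C^\infty$.

## 2. Continuations

An *orbit* of a map $g$ is a sequence $(u_k)_{k\in\mathbb Z}$ with $u_{k+1}=g(u_k)$. A set is *invariant* if it is a union of orbits. We write $\operatorname{Inv}(g,U)$ for the union of the orbits contained in $U$.

Let $g_s$, $s\in I$, be a continuous family of self-maps of a Euclidean space, where $I$ is an interval. A family of compact sets $S_s$ is a *continuation* if for each $s_0\in I$ there is a compact set $U$ such that

$$S_s=\operatorname{Inv}(g_s,U)\subset\operatorname{int}U\qquad\text{for all }s\in I\text{ near }s_0 .$$

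Its *graph* is $\{(s,u):u\in S_s\}$. If $I=[s_0,s_1]$, we say that $S_{s_0}$ *continues to* $S_{s_1}$.

If $s_i\to s$, then any sequence of $g_{s_i}$-orbits in a fixed compact set has a subsequence converging termwise to a $g_s$-orbit. Hence the graph over a compact interval is compact, and $U$ may be replaced by any smaller compact neighborhood of $S_{s_0}$.

It follows that continuations depend only on the maps near the graph, and that they can be reparametrized and concatenated. A finite disjoint union of continuations is also a continuation: choose disjoint neighborhoods $U_i$ with $g_s(U_i)\cap U_j=\emptyset$ for $i\ne j$.

## 3. One family that performs every period doubling

### 3.1. Codes

Fix $d\ge2$ and put $b=100d$. A *code* is a finite nonempty set $C$ of nonempty words in the letters $1,\dots,d$, none of which is a prefix of another. If $W\in C$, then

$$C'=(C\setminus\{W\})\cup\{WB:B\in C\} \tag{2}$$

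is again a code.

Let $\Omega_C$ be the compact space of bi-infinite concatenations of words of $C$, with the ends of the words marked. An element is a sequence $(\delta_k,\zeta_k)_{k\in\mathbb Z}$. Here $\delta_k$ is a letter, and $\zeta_k$ is $1$ at the last position of each word and $0$ elsewhere. We call the words in such a sequence *blocks*.

If the words of $C$ have length at most $L$, then a sequence belongs to $\Omega_C$ as soon as each of its windows of length $L+1$ occurs in an element of $\Omega_C$.

For a bounded real sequence $\delta$, put

$$\langle\delta\rangle_k=\sum_{i\ge0}\delta_{k+i}\,b^{-i}.$$

This is the unique bounded complex solution of $x_{k+1}=b(x_k-\delta_k)$. If all $\delta_k$ lie in $[0,d]$, then $0\le\langle\delta\rangle_k-\delta_k<1/50$.

### 3.2. The maps

Fix $\omega\in\mathbb C$ of modulus one that is not a root of unity. Fix smooth functions on $\mathbb R$ as follows.

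- $D(r+1)=D(r)+1$, and $D=0$ on $[-\frac14,\frac14]$.
- $0\le\chi\le1$, $\chi=1$ on $[-\frac14,\frac14]$, and $\chi=0$ outside $(-\frac12,\frac12)$.
- $\sigma$ is nondecreasing, $\sigma=0$ on $(-\infty,\frac14]$, $\sigma(1-r)=1-\sigma(r)$, and $\sigma(r)<r$ for $0<r<\frac12$.

Put $T(x)=b(x-D(\operatorname{Re}x))$. On $\mathbb R$ this function is periodic, hence bounded.

The state and the parameter are

$$\xi=(x,z,v,m,w)\in E=\mathbb C\times\mathbb R^3\times\mathbb C,\qquad \lambda=(a,c,\theta,\tau,\mu,\nu)\in\mathbb R^6 .$$

Define

$$M=\sigma(m)\,\chi(\operatorname{Re}x-v),\qquad J=M\,\chi(T(v)),\qquad \rho=(1-\tau J)D(z)+\tau J\mu .$$

Let $G^0_\lambda:E\to E$ be given by

$$\begin{aligned}
x'&=T(x),\\
z'&=b(z-\rho),\\
v'&=\rho a+(1-\rho)T(v),\\
m'&=(\rho+(1-\rho)M)(1-\theta J),\\
w'&=\rho+(1-\rho)\omega w+\mathrm i\,c\rho(1-\rho).
\end{aligned}\tag{3}$$

Informally, $x$ stores the letters still to be read, and $z$ stores the ends of the blocks. In each block, $v$ runs through a word encoded by $a$, and $m$ records whether the block has matched that word so far. The function $J$ signals a complete match. The coordinate $w$ rotates and is reset at the end of each block.

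Let $G^1_\lambda$ be given, with $\rho_1=D(z)$, by

$$\begin{aligned}
x'&=b(x-D(v)), & z'&=T(z), & v'&=\rho_1a+(1-\rho_1)T(v),\\
m'&=\rho_1(1-\sigma(m))+(1-\rho_1)\sigma(m), & w'&=\rho_1+(1-\rho_1)\omega w .
\end{aligned}$$

Our family is

$$G_\lambda=(1-\nu)G^0_\lambda+\nu G^1_\lambda .$$

It is smooth in $(\lambda,\xi)$. Put $\lambda_0=(0,0,0,0,1,0)$ and $\lambda_*=(0,0,0,0,0,1)$.

When $\tau=\nu=0$ and $0\le\theta\le1$, let $S(C,\lambda)$ be the union of those $G_\lambda$-orbits for which $(x_k,z_k)=(\langle\delta\rangle_k,\langle\zeta\rangle_k)$ for some $(\delta,\zeta)\in\Omega_C$. Write $S(C)=S(C,\lambda_0)$.

**Lemma 1.** *The sets $S(C,\lambda)$ form a continuation along any path of such parameters.*

*Proof.* Here $\rho=D(z)$, and $(x,z)$ evolves by $T\times T$. Let

$$B_C=\{(\langle\delta\rangle_0,\langle\zeta\rangle_0):(\delta,\zeta)\in\Omega_C\}.$$

Suppose an orbit of $T\times T$ stays in a small compact neighborhood $U$ of $B_C$. By continuity, its digit sequence $(\delta_k,\zeta_k)=(D(\operatorname{Re}x_k),D(z_k))$ agrees on each window of length $L+1$ with an element of $\Omega_C$. So $(\delta,\zeta)\in\Omega_C$, and the orbit is $(\langle\delta\rangle,\langle\zeta\rangle)$.

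On any $G_\lambda$-orbit over it, each block starts with $v=a$ and $w=1$. At all times $|v|\le\max(|a|,\sup_{\mathbb R}|T|)$, $0\le m\le1$ and $|w|=1$. Thus the product of $U$ with a large ball is the required neighborhood. ∎

### 3.3. The doubling step

**Proposition 2.** *For each $n\ge1$ there is a periodic orbit $Q_n$ of $G_{\lambda_*}$, of least period $n$, with the following property. Let $C$ be a code, let $W$ be a shortest word of $C$, and let $n$ be its length. Then there are a parameter $\lambda_W$ and compact $G_{\lambda_W}$-invariant sets $R\supset A\cup P$ such that:*

**(a)** *$S(C)$ continues to $R$ along a polygonal path from $\lambda_0$ to $\lambda_W$.*

**(b)** *The function $\ell=|2m-1|$ equals $1$ on $A$ and $0$ on $P$. On $R$, the inequality $\ell\ge\frac12$ implies $\ell\circ G_{\lambda_W}=1$. An orbit in $R$ lies in $A$ if $\ell\ge\frac12$ along it, and lies in $P$ if $\ell\le\frac12$ along it.*

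**(c)** *$A$ continues to $S(C')$ along a polygonal path from $\lambda_W$ to $\lambda_0$.*

**(d)** *$P$ continues to $Q_n$ along a polygonal path from $\lambda_W$ to $\lambda_*$.*

**(e)** *All parameters and sets in these continuations are bounded independently of $C$ and $W$. On their orbits $|w_k|\ge\frac18$. Moreover $w_{k+1}=\omega w_k$, except at a set of times any two of which differ by at least $n$.*

*Proof.* Write $W=W_0\cdots W_{n-1}$ and put

$$a_W=\sum_{i<n}W_ib^{-i},\qquad c_W=\operatorname{sign}\operatorname{Im}\omega^n,\qquad \lambda_W=(a_W,c_W,1,0,1,0).$$

We have $0\le T^i(a_W)-W_i<1/50$ for $i<n$, and $T^i(a_W)=0$ for $i\ge n$. So if $x=\langle\delta\rangle_k$ for a sequence of letters $\delta$, and $v=T^i(a_W)$, then

$$\chi(\operatorname{Re}x-v)=\begin{cases}1&\text{if } i<n\text{ and }\delta_k=W_i,\\0&\text{otherwise,}\end{cases}
\qquad
\chi(T(v))=\begin{cases}1&\text{if } i\ge n-1,\\0&\text{otherwise.}\end{cases}\tag{4}$$

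These values do not change if $x$ and $v$ are moved by at most $1/(100b)$.

**Proof of (a).** Put $R=S(C,\lambda_W)$ and apply Lemma 1 to the segment from $\lambda_0$ to $\lambda_W$.

**Proof of (b).** Consider an orbit in $R$, and number the positions in each block from $0$. At position $i$ we have $v=T^i(a_W)$.

A block $B\ne W$ first differs from $W$ at a position less than both $n$ and the length of $B$, because $C$ is a code. Before this position $\chi(T(v))=0$. From this position to the end of the block, $M=0$. So $J=0$ throughout $B$, and the next block starts with $m=1$.

In a block $W$, we have $m'=\sigma(m)$ at every position but the last. At the last position, $J=\sigma(m)$ and $m'=1-\sigma(m)$.

Thus at every step $m'\in\{\sigma(m),1-\sigma(m),0,1\}$. It follows that $\ell\ge\frac12$ implies $\ell'=1$, and that $0<\ell\le\frac12$ implies $\ell'\ge|2\sigma(m)-1|>\ell$.

Let $A$ be the union of the orbits in $R$ on which $m\in\{0,1\}$. Let $P$ be the periodic orbit on which every block is $W$ and $m\equiv\frac12$. An orbit with $\ell\ge\frac12$ throughout lies in $A$. If $\ell$ is ever positive on an orbit, it eventually exceeds $\frac12$. So an orbit with $\ell\le\frac12$ throughout has $m\equiv\frac12$. All its blocks are then $W$, and it is $P$.

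**Proof of (c).** We move $(\tau,\mu)$ along the polygon

$$(0,1)\to(1,1)\to(1,0)\to(0,0), \tag{5}$$

keeping the other coordinates of $\lambda_W$ fixed. On this polygon, $\tau=1$ or $\mu\in\{0,1\}$.

*Model orbits.* Take $(\delta,\zeta)\in\Omega_{C'}$. In each block of the form $WB$, call the last position of the prefix $W$ a *joint*. Let $\iota_k$ be the indicator function of the joints, and put

$$\rho_k=\zeta_k+\mu\iota_k,\qquad x_k=\langle\delta\rangle_k,\qquad z_k=\langle\rho\rangle_k .$$

Start each block with $(v,m,w)=(a_W,1,1)$, and let these three coordinates evolve by (3) with $\rho=\rho_k$.

In a block from $C\setminus\{W\}$ we get $J=0$ throughout, as above. In a block $WB$ we get $m=1$ along $W$, with $J=1$ only at the joint, and then $m=M=J=0$ along $B$. Thus $J_k=\iota_k$, and the next block does start with $(a_W,1,1)$.

The expression $(1-\tau J)D(z)+\tau J\mu$ equals $D(z_k)=\zeta_k$ away from the joints. At a joint it equals $\mu$, because $\tau=1$ or $\mu\in\{0,1\}$. So it always equals $\rho_k$, and we have defined an orbit of $G_\lambda$. Call it a *model orbit*. The union $A_\mu$ of the model orbits is compact and depends continuously on $\mu$.

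*Isolation.* If each coordinate of a point of $A_\mu$ is moved by at most $1/(100b)$, the four numbers

$$D(\operatorname{Re}x),\quad M,\quad J,\quad\rho \tag{6}$$

do not change. This is clear for the first. For $M$ and $J$, either $m=0$ and $\sigma$ vanishes nearby, or $m=1$ and (4) applies. For $\rho$, either $z$ is within $1/50$ of an integer, or $\tau J=1$ and $D(z)$ does not enter the formula.

Let $L'$ be the maximal length of a word of $C'$. By uniform continuity there is $\gamma>0$, valid along all of (5), with the following property. If an orbit stays within $\gamma$ of $A_\mu$, then its data (6) agree on every window of length $L'+1$ with those of some model orbit.

For such an orbit put $\delta_k=D(\operatorname{Re}x_k)$ and $\zeta_k=(1-J_k)\rho_k$. Then $(\delta,\zeta)\in\Omega_{C'}$. The data of a model orbit on a block depend only on the word in that block. Hence our orbit has the same data, at all times, as the model orbit of $(\delta,\zeta)$.

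These data determine $x$ and $z$, by uniqueness of bounded solutions. They determine $m$ by (3). They determine $v$ and $w$, which are reset at the end of each block. So our orbit is that model orbit. Therefore $A_\mu$ is a continuation along (5).

*The endpoints.* On an orbit in $A$, a block starts with $m=0$ exactly when it follows a block $W$ that started with $m=1$. Fusing each such pair of blocks gives an element of $\Omega_{C'}$, whose model orbit for $\mu=1$ is the given orbit. Conversely, every model orbit for $\mu=1$ lies in $A$. So $A_1=A$.

At the final parameter $\lambda'=(a_W,c_W,1,0,0,0)$, consider any orbit in $S(C',\lambda')$. We have $J=0$ at the end of every block. For blocks in $C\setminus\{W\}$ this was shown in (b), and for blocks $WB$ it follows from (4). So every block starts with $(a_W,1,1)$, and the orbit is a model orbit. Thus $A_0=S(C',\lambda')$. Lemma 1 continues this set to $S(C')$ along the segment from $\lambda'$ to $\lambda_0$.

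**Proof of (d).** The map $G^1_\lambda$ depends only on the coordinate $a$ of $\lambda$. Let $\zeta$ be the $n$-periodic sequence with $\zeta_0=\dots=\zeta_{n-2}=0$ and $\zeta_{n-1}=1$. Define an $n$-periodic orbit $P_n(a)$ of $G^1_\lambda$ by

$$v_i=T^i(a),\quad w_i=\omega^i\quad(0\le i<n),\qquad z=\langle\zeta\rangle,\qquad m\equiv\tfrac12,\qquad x=\langle D(v)\rangle .$$

It has least period $n$ and depends continuously on $a$.

Consider a bounded orbit of $G^1_\lambda$ whose $z$-coordinate stays near that of $P_n(a)$ and on which $|m-\frac12|\le\frac18$. As in Lemma 1, $z=\langle\zeta\rangle$ up to a shift. This determines $v$ and $w$, and then $x$. As in (b), $m\equiv\frac12$. So the orbit is $P_n(a)$, and $P_n(a)$ is a continuation in $a$.

Now $P=P_n(a_W)$. Near $P$, at the parameter $\lambda_W$, we have

$$D(\operatorname{Re}x)=D(v),\qquad \rho=D(z)\in\{0,1\},\qquad M=\sigma(m),\qquad J=\rho\,\sigma(m).$$

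Hence $G^0_{\lambda_W}=G^1_{\lambda_W}$ near $P$. We can therefore raise $\nu$ from $0$ to $1$ without changing the map near $P$. We then move along a segment to $\lambda_*$. This continues $P$ to $Q_n:=P_n(0)$, which depends only on $n$.

**Proof of (e).** On all these paths $|a|\le d+1$, and the other parameters lie in $[-1,1]$. The explicit descriptions above give uniform bounds on the sets, since $T$ is bounded on $\mathbb R$.

The relation $w'=\omega w$ can fail only at ends of blocks and at joints. These are at least $n$ apart, because $W$ is a shortest word.

Finally, $|w|=1$ except between a joint and the end of its block. There

$$|w|=|\mu+(1-\mu)\omega^n+\mathrm i\,c_W\mu(1-\mu)| .$$

Put $\alpha=\mu(1-\mu)$. By the choice of $c_W$, the imaginary part has absolute value at least $\alpha$. The modulus is also at least $|2\mu-1|-\alpha=\sqrt{1-4\alpha}-\alpha$. One of these two bounds is at least $\frac18$. ∎

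## 4. All the cascades in a one-parameter family

### 4.1. The sequence of codes

Let $C_1$ be the set of one-letter words. Inductively, choose a shortest word $W^{(j)}$ of $C_j$, let $n_j$ be its length, and form $C_{j+1}$ by (2). Each step removes a shortest word and adds only longer words. Hence $n_j\to\infty$.

Every positive integer occurs among the $n_j$. To see this, let $C(t)=\sum_{B\in C}t^{|B|}$, where $|B|$ is the length of $B$. By (2),

$$1-C_{j+1}(t)=(1+t^{n_j})(1-C_j(t)).$$

So, as formal power series,

$$\prod_j(1+t^{n_j})=\frac1{1-dt}=\prod_{n\ge1}(1-t^n)^{-o_n}=\prod_{n\ge1}\prod_{k\ge0}(1+t^{2^kn})^{o_n}.$$

Here $o_n\ge1$ is the number of orbits of least period $n$ of the full shift on $d$ symbols, and the middle equality is the Euler product for its zeta function. The exponents in a product $\prod_n(1+t^n)^{k_n}$ are uniquely determined. Hence at least $o_n$ of the $n_j$ equal $n$.

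### 4.2. The initial map

Let $\Delta_i=\{x\in\mathbb C:|x-i|\le\frac1{10}\}$ for $i=1,\dots,d$. There is a smooth map $h:\mathbb C\to\mathbb C$ with

$$h(x)=b(x-i)\ \text{ on }\Delta_i,\qquad |h(x)|\ge2|x|+2d\ \text{ outside }\textstyle\bigcup_i\Delta_i .$$

To construct it, start with $e^{k(x)}\prod_i(x-i)$. Here $k$ is smooth, has compact support, and equals a branch of $\log\bigl(b/\prod_{l\ne i}(x-l)\bigr)$ near $\Delta_i$. This function has no zeros outside the discs. On their boundaries its modulus is $10d>2|x|+2d$. Multiply it by a smooth positive function that equals $1$ on the discs and is large enough elsewhere.

The map $h$ is proper. It has degree $d$, as one sees by counting its zeros. Every point outside the discs escapes to infinity.

Let $X=\mathbb R^7\times E\cong\mathbb R^{14}$. Write its points as $u=(p,\xi)$, with $p=(\lambda,y)\in\mathbb R^6\times\mathbb R$. Put $p_0=(\lambda_0,0)$ and

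$$g_*(p,\xi)=\bigl(p_0;\ h(x),\ b(z-1),\ 0,\ 1,\ 1\bigr).$$

The union of the bounded orbits of $g_*$ is $Z_*=\{p_0\}\times S(C_1)$. Near $S(C_1)$, the $E$-component of $g_*$ agrees with $G_{\lambda_0}$.

### 4.3. The family

Let $\beta(r)=e^{-1/r}$ for $r>0$, and $\beta(r)=0$ for $r\le0$.

**Lemma 3.** *Let $\eta:[0,1)\to(0,\infty)$ be nonincreasing. Let $\Pi$ be a smooth vector-valued function on $[0,1)\times X$ that vanishes outside a bounded set. Then there is a smooth function $\kappa:\mathbb R\to[0,\infty)$, positive exactly on $(-\infty,1)$, such that $\kappa\le\eta$ on $[0,1)$ and $\kappa(s)\Pi(s,u)$ extends smoothly by zero to $s\ge1$.*

*Proof.* Take $\kappa(s)=\sum_{i\ge1}c_i\,\beta(1-2^{-i}-s)$. Choose $c_i>0$ so small that the $i$-th term is at most $2^{-i}\eta(1-2^{-i})$, and that this term and its product with $\Pi$ have $C^i$ norm at most $2^{-i}$. ∎

For $Z\subset\mathbb R\times X$ we write $Z_s=\{u:(s,u)\in Z\}$.

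**Proposition 4.** *There are a smooth family $g_s:X\to X$, $s\in\mathbb R$, numbers $0=e_0<e_1<\cdots$ tending to $1$, and a bounded set $Z=\bigcup_{j\ge1}Z^j\subset[0,1)\times X$ with the following properties.*

**(i)** *The function $g_s(u)-g_*(u)$ has compact support in $(0,\infty)\times X$, and $Z_0=Z_*$.*

**(ii)** *$Z^j$ is the graph of a continuation over $[e_{j-1},e_j]$, and $Z^{j+1}_{e_j}\subset Z^j_{e_j}$.*

**(iii)** *For each $j\ge1$ there are $\gamma_j\in(0,e_j-e_{j-1})$ and a continuous function $\ell_j$ on $Z\cap\{s\ge e_j-\gamma_j\}$ such that*

$$\ell_j(s,u)\ge\tfrac12\ \Longrightarrow\ \ell_j(s,g_s(u))>\tfrac12 .$$

*Any $g_{e_j}$-orbit in $Z_{e_j}$ on which $\ell_j\ge\frac12$ throughout, or $\ell_j\le\frac12$ throughout, lies in $Z^{j+1}_{e_j}$.*

**(iv)** *The set $Z_{\lim}=\{u:(1,u)\in\overline Z\}$ contains exactly one periodic orbit of $g_1$ of each least period $n\ge1$.*

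*Proof.* Choose $0<r_0<e_1<r_1<e_2<\cdots$ tending to $1$. Apply Proposition 2 to $(C_j,W^{(j)})$, and call the resulting parameter and sets $\lambda_j,R_j,A_j,P_j$.

*The branches.* Define a path $\lambda(s)$, $0\le s<1$, as follows. It equals $\lambda_0$ on $[0,r_0]$. It follows the $j$-th path (a) on $[r_{j-1},e_j]$ and the $j$-th path (c) on $[e_j,r_j]$.

For each $j$, define a path $\lambda^j(s)$, $e_j\le s<1$. It follows the $j$-th path (d) on $[e_j,r_j]$ and then stays at $\lambda_*$.

Parametrize all these paths smoothly, so that they are constant near the times at which they visit vertices. Choose $\gamma_j>0$ so that $[e_j-2\gamma_j,e_j+2\gamma_j]\subset(r_{j-1},r_j)$, and so that on this interval $\lambda$ and $\lambda^j$ rest at $\lambda_j$ wherever they are defined. Put

$$p(s)=(\lambda(s),0),\qquad p^j(s)=\bigl(\lambda^j(s),\,(1-s)\beta(s-e_j-\gamma_j)\bigr).$$

Over $p(s)$ place the set $S(C_1)$ for $s\le r_0$, and afterwards the sets given by the continuations (a) and (c). Call this the *main branch*. Over $p^j(s)$ place the sets given by the $j$-th continuation (d), ending with $Q_{n_j}$. Call this the *$j$-th side branch*.

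Let $Z^j$ consist of the main branch and the side branches $1,\dots,j-1$ over $[e_{j-1},e_j]$. At $s=e_j$, the main branch is understood to be $R_j$ in $Z^j$ and $A_j$ in $Z^{j+1}$. Since $A_j\cup P_j\subset R_j$, we have $Z^{j+1}_{e_j}\subset Z^j_{e_j}$.

The branches in each $Z^j$ are disjoint. Their $y$-coordinates differ, except for the main branch and the $i$-th side branch when $e_i\le s\le e_i+\gamma_i$. In that case they are disjoint because $A_i\cap P_i=\emptyset$. The set $Z$ is closed in $[0,1)\times X$, and it is bounded by (e).

*The maps.* Every point of $Z$ has a neighborhood in which all the branches present have the same path in $\mathbb R^7$. Indeed, distinct branches touch only at the times $e_j$, and near $e_j$ the paths $p$ and $p^j$ are the same constant.

A partition of unity therefore gives a smooth map $\Pi:[0,1)\times X\to\mathbb R^7$, vanishing outside a bounded set, that equals $p(s)$ near the main branch and $p^j(s)$ near the $j$-th side branch. Take $\kappa$ from Lemma 3 with $\eta=1$. For $s\ge0$ put

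$$\hat g_s(p,\xi)=\bigl((1-\kappa(s))p+\kappa(s)\Pi(s,p,\xi),\ G_\lambda(\xi)\bigr),\qquad p=(\lambda,y).$$

This is smooth, including at $s=1$.

Choose a smooth function $\psi:\mathbb R\times X\to[0,1]$ that has compact support in $(0,\infty)\times X$ and equals $1$ near $\overline Z\cap\{s\ge r_0/2\}$. Define

$$g_s=g_*+\psi(s,\cdot)(\hat g_s-g_*).$$

Then (i) holds.

*Proof of (ii).* Let $r_0/2\le s<1$. Consider a $g_s$-orbit that stays near a branch with path $\pi$. It satisfies

$$p_{k+1}-\pi(s)=(1-\kappa(s))(p_k-\pi(s)).$$

The orbit is bounded in the past and $0<\kappa(s)\le1$, so $p_k\equiv\pi(s)$. Its $E$-component is then an orbit of the corresponding map $G_\lambda$, and Proposition 2 shows that the orbit lies in the branch. The neighborhoods used here can be chosen locally uniformly in $s$.

For $s<r_0$, an orbit near $Z_*$ satisfies $|p'-p_0|\le(1-\kappa(s))|p-p_0|$, so again $p\equiv p_0$. Near $Z_*$, the maps $\hat g_s$ and $g_*$ agree on $\{p=p_0\}$. So the orbit lies in $Z_*$.

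Each branch of $Z^j$ is thus a continuation, and so is their disjoint union.

*Proof of (iii).* On the main branch over $[e_j-\gamma_j,e_j]$, where the set is $R_j$, put $\ell_j=|2m-1|$. On the $j$-th side branch put $\ell_j=0$. At all other points of $Z\cap\{s\ge e_j-\gamma_j\}$ put $\ell_j=1$. This function is continuous, because $|2m-1|$ equals $1$ on $A_j$ and $0$ on $P_j$. The required properties follow from (b).

*Proof of (iv).* On $Z_{\lim}$ we have $g_1(p,\xi)=(p,G_\lambda(\xi))$. As $s\to1$, the $j$-th side branch converges to $\{(\lambda_*,0)\}\times Q_{n_j}$. By §4.1, these limits give exactly one periodic orbit of each least period.

Any other point of $Z_{\lim}$ is a limit of points belonging to the continuations of steps $j_i$, with $j_i\to\infty$. Their forward orbits converge termwise to its forward orbit. By (e), and since $n_{j_i}\to\infty$, this orbit satisfies $|w_k|\ge\frac18$ for all $k$, and $w_{k+1}=\omega w_k$ for all but at most one $k$. Since $\omega$ is not a root of unity, the orbit is not periodic. ∎

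## 5. Removing all other periodic orbits

The maps $g_s$ have many periodic orbits, both in $Z$ and outside it. We now remove all of them except those in (iv).

**Proposition 5.** *There is a smooth map $F:\mathbb R^2\times X\to\mathbb R^2\times X$ that has exactly one periodic orbit of each least period $n\ge1$, and such that*

$$F(s,t,u)-\bigl(2s+t,\ s+t,\ g_*(u)\bigr)$$

*is bounded.*

*Proof.* **Step 1: a thickening of $Z$.** Let

$$Y^j=\{(s,u):e_{j-1}\le s\le e_j,\ \operatorname{dist}((s,u),Z^j)\le\varrho_j\}.$$

By (ii) and compactness, we can choose numbers $\varrho_j>0$ successively, with $\varrho_j\to0$, so that every $g_s$-orbit in $Y^j_s$ lies in $Z^j_s$ and so that $Y^{j+1}_{e_j}\subset Y^j_{e_j}$. Put

$$Y=\bigl((-\infty,0]\times X\bigr)\cup\bigcup_jY^j .$$

This set has three properties.

- **(Y1)** For $0\le s<1$, every bounded $g_s$-orbit in $Y_s$ lies in $Z_s$.
- **(Y2)** A point of $Z$ that is not interior to $Y$ has the form $(e_j,u)$, with $j\ge1$ and $u\notin Z^{j+1}_{e_j}$.
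- **(Y3)** $\overline Y=Y\cup(\{1\}\times Z_{\lim})$.

Every closed subset of a Euclidean space is the zero set of a bounded nonnegative smooth function. Take such a function for $\overline Y$. Add to it a nonnegative smooth function of $s$ that vanishes for $s\le1$ and equals $s$ for $s\ge2$. We obtain a smooth function $\varphi\ge0$ with zero set $\overline Y$, such that $\varphi(s,u)-\max(s,0)$ is bounded.

**Step 2: cycles with small steps.** All periodic sequences that satisfy $u_{k+1}=g_{s_k}(u_k)$, for any real numbers $s_k$, lie in one compact subset of $X$. Indeed, by (i) the coordinates other than $x$ and $z$ are bounded. We also have $|x_{k+1}|\ge2|x_k|-\text{const}$, and likewise for $z$. Applying these inequalities where $|x_k|$ or $|z_k|$ is largest bounds those two coordinates.

Let $\eta:[0,1)\to(0,\infty)$ be a function. An *$\eta$-cycle* is a periodic sequence $(s_k,u_k)$ in $[0,1)\times X$ such that, for all $k$,

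$$u_{k+1}=g_{s_k}(u_k),\qquad |s_{k\pm1}-s_k|\le2\eta(s_k),\qquad \varphi(s_k,u_k)\le5\eta(s_k).$$

We use the following limit principle.

**(L)** *Let $(s^i_k,u^i_k)$ be $\eta_i$-cycles. Suppose that $s^i_0\to s<1$ and that $\eta_i\to0$ uniformly near $s$. Then a subsequence converges termwise to $(s,u_k)$, where $(u_k)$ is a $g_s$-orbit in $Z_s$.*

Indeed, induction on $|k|$ gives $s^i_k\to s$. A diagonal subsequence converges to a bounded $g_s$-orbit on which $\varphi=0$. By (Y1), it lies in $Z_s$.

**Claim.** *There is a nonincreasing function $\eta:[0,1)\to(0,\infty)$ such that, on every $\eta$-cycle, each point where $s_k$ is minimal belongs to $Y$.*

To prove the claim, extend each $\ell_j$ continuously to $[e_j-\gamma_j,1)\times X$. Cover $[0,1)$ by the intervals $I=[1-2^{-i},1-2^{-i-1}]$, $i\ge0$. We say that $\eta$ is *small near $I$* if, on $I$ and the adjacent intervals, it is below a suitable positive constant that depends on $I$.

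First, if $\eta$ is small near $I$, then every $\eta$-cycle satisfies the following implication whenever $s_k\in I$:

$$s_k,s_{k+1}\ge e_j-\gamma_j\ \text{ and }\ \ell_j(s_k,u_k)\ge\tfrac12\quad\Longrightarrow\quad\ell_j(s_{k+1},u_{k+1})>\tfrac12 . \tag{7}$$

Only finitely many $j$ are relevant for a given $I$. If no constant sufficed, (L) would therefore give a counterexample to the first assertion of (iii).

Second, if $\eta$ is small near $I$, then the following holds. Whenever an $\eta$-cycle satisfies (7) for all $j$ and $k$, and $s_0=\min_ks_k$ lies in $I$, we have $(s_0,u_0)\in Y$.

Suppose that no constant suffices. By (L), a sequence of counterexamples converges termwise to an orbit $(s,u_k)$ in $Z$, and $(s,u_0)$ is not interior to $Y$. By (Y2), $s=e_j$ and $u_0\notin Z^{j+1}_{e_j}$ for some $j$.

The minima of these cycles tend to $e_j$. So all but finitely many of the cycles lie entirely in $\{s\ge e_j-\gamma_j\}$. By (7) and periodicity, each such cycle has either $\ell_j>\frac12$ throughout or $\ell_j<\frac12$ throughout. The limit orbit therefore has $\ell_j\ge\frac12$ throughout or $\ell_j\le\frac12$ throughout. By (iii) it lies in $Z^{j+1}_{e_j}$, a contradiction.

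We have imposed positive upper bounds on $\eta$ on a locally finite family of intervals. A positive nonincreasing function satisfying all of them exists. This proves the claim.

**Step 3: the map.** Fix this $\eta$, and put $\eta=0$ on $[1,\infty)$. Let $q(t)=t^2/(1+t^2)$. This function increases with $|t|$ and satisfies $q(t)\le|t|/2$.

By Lemma 3 there is a smooth function $\varepsilon\ge0$, positive exactly on $(-\infty,1)$, such that

$$\varepsilon(s)\le q(\eta(s))\le\eta(s)\qquad\text{for }s\ge0 .$$

After modifying it on $(-\infty,0)$, we may assume that $\varepsilon(s)=-s$ for $s\le-1$. Define $F(s,t,u)=(s',t',u')$ by

$$t'=t+q(t)+\varphi(s,u)-\varepsilon(s),\qquad s'=s+t',\qquad u'=g_s(u). \tag{8}$$

The functions $q$, $\varphi-\varepsilon-s$ and $g_s-g_*$ are bounded. This gives the boundedness assertion.

**Step 4: its periodic orbits.** Let $(s_k,t_k,u_k)$ be a periodic orbit of $F$, indexed so that $s_0=\min_ks_k$. Note that $t_k=s_k-s_{k-1}$.

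Suppose that $s_0<1$. Since $t_0\le0\le t_1$ and $t_0+q(t_0)\le0$, equation (8) gives $\varphi(s_0,u_0)\ge\varepsilon(s_0)>0$. Hence

$$(s_0,u_0)\notin Y . \tag{9}$$

In particular, all $s_k$ are positive. We show that $(s_k,u_k)$ is an $\eta$-cycle.

If $t_k>\eta(s_k)$, then $q(t_k)>\varepsilon(s_k)$. So $t_{k+1}>t_k>0$ and $s_{k+1}>s_k$. Since $\eta$ is nonincreasing, $t_{k+1}>\eta(s_{k+1})$. Then $t$ would increase forever, which is impossible on a periodic orbit. Thus $t_k\le\eta(s_k)$ for all $k$.

Next suppose that $t_k\ge-2\eta(s_k)$, as is true for $k=1$. If $t_k\ge-\eta(s_k)$, then $t_{k+1}\ge t_k-\varepsilon(s_k)\ge-2\eta(s_k)$. If $t_k<-\eta(s_k)$, then $q(t_k)\ge\varepsilon(s_k)$, so $t_{k+1}\ge t_k\ge-2\eta(s_k)$. If $t_{k+1}$ is negative, then $s_{k+1}<s_k$ and so $\eta(s_{k+1})\ge\eta(s_k)$. In all cases $t_{k+1}\ge-2\eta(s_{k+1})$. By induction and periodicity, these lower bounds hold for all $k$.

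If $t_{k+1}$ is positive, then $t_{k+1}\le\eta(s_{k+1})\le\eta(s_k)$. Altogether,

$$|t_k|\le2\eta(s_k),\qquad|t_{k+1}|\le2\eta(s_k)\qquad\text{for all }k .$$

If some $s_k\ge1$, these bounds force $s$ to be constant from then on, which contradicts $s_0<1$. So all $s_k$ lie in $(0,1)$. Finally, (8) gives

$$\varphi(s_k,u_k)\le t_{k+1}-t_k+\varepsilon(s_k)\le5\eta(s_k).$$

Thus $(s_k,u_k)$ is an $\eta$-cycle, and (9) contradicts the Claim.

Therefore $s_k\ge1$ for all $k$. Then $t_{k+1}-t_k=q(t_k)+\varphi(s_k,u_k)$. Summing over a period gives $t_k=0$ and $\varphi(s_k,u_k)=0$ for all $k$. By (Y3), $s_k=1$ and $(u_k)$ is a periodic orbit of $g_1$ in $Z_{\lim}$.

Conversely, each such orbit gives a periodic orbit $(1,0,u_k)$ of $F$ with the same least period. Now apply (iv). ∎

## 6. Proof of the theorem

The map $F$ acts on $\mathbb R^{16}$. The linear map $(s,t)\mapsto(2s+t,s+t)$ has eigenvalues $(3\pm\sqrt5)/2$. One is greater than $2$ and the other lies in $(0,\frac12)$.

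Take the product of $F$ with $N-16\ge1$ maps $r\mapsto\pm2r$ of the line. This does not change the number of periodic orbits of any period. We still call the map $F$.

Collect $x$, $z$, the expanding coordinate in the $(s,t)$-plane and the new coordinates into $U\in\mathbb R^{N-12}$. Collect $p$, $v$, $m$, $w$ and the contracting coordinate into $V\in\mathbb R^{12}=\mathbb C^6$. By Proposition 5,

$$F(U,V)=(F_1,F_2)=(\Lambda(U),BV)+\text{a bounded map}.$$

Here $B$ is linear with $\|B\|\le\frac12$. The map $\Lambda$ is the product of $h$ with an expanding linear map, and $|\Lambda(U)|\ge2|U|-\text{const}$. By choosing the signs, we give $\Lambda$ the required degree $\pm d$.

*Making infinity attracting.* Choose $K>0$ with $|F_2|\le|V|/2+K/4$. Choose a smooth function $\chi_1:[0,\infty)\to[0,1]$ that equals $0$ on $[0,K]$ and $1$ on $[2K,\infty)$. Choose a smooth nondecreasing function $\chi_2$ that equals $\frac12$ on $[0,2K]$, equals $2$ near infinity, and equals $1$ only at $3K$. Put

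$$H(U,V)=\Bigl(F_1(U,V),\ (1-\chi_1(|V|))F_2(U,V)+\chi_1(|V|)\chi_2(|V|)\,\omega V\Bigr).$$

The region $|V|\le K$ is mapped into $|V|<K$. The modulus $|V|$ strictly decreases when $K\le|V|<3K$, and strictly increases when $|V|>3K$. When $|V|=3K$ we have $V'=\omega V$, so there are no periodic points there.

Hence all periodic orbits of $H$ lie in $|V|<K$, where $H=F$. All periodic orbits of $F$ lie there too. So $H$ and $F$ have the same periodic orbits.

The map $H$ differs from $(\Lambda(U),2\omega V)$ by a bounded map. It is therefore proper, of degree $\pm d$. Also, there is $K_1>0$ such that $|H(\mathbf u)|\ge\frac32|\mathbf u|$ for all $\mathbf u\in\mathbb R^N$ with $|\mathbf u|\ge K_1$.

*Compactification.* Write $S^N=\mathbb R^N\cup\{\infty\}$. Choose a smooth function $\chi_3:[0,\infty)\to[0,1]$ that equals $1$ on $[0,K_1]$ and $0$ on $[2K_1,\infty)$. Define

$$\Gamma(\mathbf u)=\mathbf u/\chi_3(|\mathbf u|),$$

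with the value $\infty$ where the denominator vanishes, and put $\Gamma(\infty)=\infty$. In the inversion chart at $\infty$, the value $\Gamma(\mathbf u)$ is $\chi_3(|\mathbf u|)\,\mathbf u/|\mathbf u|^2$. So $\Gamma$ is a smooth self-map of $S^N$. It has degree one and satisfies $|\Gamma(\mathbf u)|\ge|\mathbf u|$.

Put $f=\Gamma\circ H$ on $\mathbb R^N$, and $f(\infty)=\infty$. Since $H$ is proper, $f$ is constant near $\infty$. So $f$ is smooth, and it has degree $\pm d$.

Under both $f$ and $H$, every point with $|\mathbf u|\ge K_1$ tends to $\infty$. The orbits contained in $|\mathbf u|<K_1$ are the same for the two maps. So the periodic orbits of $f$ are those of $H$, together with the fixed point $\infty$. By Proposition 5, $f$ has exactly two fixed points and exactly one periodic orbit of each least period $n\ge2$.

Finally, $L(f^n)=1+(-1)^N(\pm d)^n$. The left side of (1) is therefore $0$, and the right side is $\log d$. ∎
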